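\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Eu}{\mathcal E}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\wh}{\widehat}

\title{Prescribing the Gauss--Bonnet curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a function on a closed connected manifold of even dimension $n\ge4$ is the Gauss--Bonnet curvature of a Riemannian metric if and only if it has the sign required by the Gauss--Bonnet--Chern theorem. In particular, every such manifold of Euler characteristic zero has a metric whose Gauss--Bonnet integrand vanishes identically. The volume form can be prescribed at the same time. Unlike on surfaces, the solutions are $C^0$-dense among the metrics with that volume form.
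\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Riemannian metric $g$ on a closed connected manifold $M$ of dimension $n=2m$ has a \emph{Gauss--Bonnet curvature} $K_g$, the Pfaffian of its curvature tensor. We normalize it so that the Gauss--Bonnet--Chern theorem \cite{Ch} reads
\[
\int_M K_g\,\vol_g=\chi(M).
\]
Thus $K_g$ is somewhere positive if $\chi(M)>0$ and somewhere negative if $\chi(M)<0$. If $\chi(M)=0$, it changes sign or vanishes identically.

On surfaces the converse is classical. Wallach and Warner \cite{WW} prescribed the curvature form, and Kazdan and Warner \cite{KW1,KW2} proved that the sign condition characterizes curvature functions; see \cite{Gl2} for a survey. The corresponding questions in higher dimensions go back to \cite{KW3,Ya}. Gluck \cite{Gl1} realized positive functions on spheres by convex hypersurfaces. For locally conformally flat metrics $K_g$ is a multiple of the $\sigma_m$-curvature \cite{Vi}, which can be studied by elliptic methods when the Schouten tensor lies in a suitable cone. Neither approach applies to a general manifold.

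\subsection*{The converse to the Gauss--Bonnet theorem}

In this paper we prove that the sign condition is sufficient in every even dimension $n\ge4$ (Corollary~\ref{cor:KW}).

The function $K=0$ already shows the difficulty. Consider the connected sum of $S^2\times S^2$ with two copies of $S^1\times S^3$. Its Euler characteristic is zero, but it has no evident metric with $K_g=0$. Diffeomorphisms, which are the main tool for nonconstant functions on surfaces, do not move the zero function. The equation has degree $m$ in the second derivatives of $g$, and its linearization at a flat metric is zero.

Nevertheless the equation is very flexible. Our main result (Theorem~\ref{thm:main}) says that for any metric $g_0$ and any function $K$ with $\int_MK\,\vol_{g_0}=\chi(M)$ there are smooth metrics $g$, arbitrarily $C^0$-close to $g_0$, with
\[
K_g=K\qquad\text{and}\qquad \vol_g=\vol_{g_0}.
\]
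This can be compared with Lohkamp's density theorems for negative scalar and Ricci curvature \cite{Lo}. Here no restriction on the sign occurs.

For the proof we slice $M$ by a Morse function $t$. Away from the critical points a metric with given volume form consists of metrics $\gamma$ on the level sets and a shift vector field $\beta$. Its Gauss--Bonnet integrand has the form $-\partial_tQ+\dv V$, where $Q$ is Chern's boundary term \cite{Ch}; compare the Hamiltonian formalism of \cite{TZ}. We let the second fundamental form oscillate rapidly in $t$ while $Q$ stays fixed. This is Gromov's convex integration \cite[\S2.4]{Gr}, with loops built from rank one lines like the laminates of \cite{MS}.

The resulting metrics have unbounded curvature, so an error cannot be removed by linearizing in the usual way. However, their derivatives \emph{along the level sets} stay bounded. We show that for generic data the shift alone controls both $Q$ and $\dv V$, by a differential operator along the level sets. The idea that underdetermined operators generically have differential right inverses is Gromov's \cite[\S2.3.8]{Gr}. To control the exceptional set we use that a D-module cannot be supported on a non-characteristic hypersurface. This is the elementary computation behind Kashiwara's equivalence and Bernstein's inequality, cf.~\cite[\S1.6]{HTT}.

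\subsection*{Outline of the paper}

Section~\ref{sec:prelim} recalls double forms and two theorems of Gromov, and computes the integrand in a foliation. Section~\ref{sec:shift} treats the equations for the shift. In Section~\ref{sec:indef} we prepare a metric that solves the problem near the critical points and whose curvature permits oscillations elsewhere. These are introduced in Section~\ref{sec:corr}.

\subsection*{Notations and assumptions}

Throughout, $M$ is closed and connected, $n=2m\ge4$ and $d=n-1$. Everything is $C^\infty$. Volume forms are positive densities, so that no orientation is needed. We write $\sigma_k$ for the $k$-th elementary symmetric function of the eigenvalues. For covectors we put $\wh\xi=\xi\otimes\xi$ and $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$. Averages over $S^1=\RR/\mathbb Z$ are denoted by $\langle\cdot\rangle$.

\section{Preliminaries}\label{sec:prelim}

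This section contains the results that we quote, together with one formula on which the rest of the paper is based.

\subsection{Double forms}

A $(p,q)$-form is an element of $\Lambda^pT^*\otimes\Lambda^qT^*$. Such forms are multiplied by taking the exterior product in each factor. Symmetric bilinear forms are $(1,1)$-forms. The algebraic curvature tensors are the linear combinations of products $\wh\eta\,\wh\zeta$, and the unit sphere has curvature $\frac12g^2$. A \emph{Codazzi tensor} is a $(1,2)$-form whose cyclic sum vanishes. We have $\wh\xi\,(\xi\odot\eta)=0$, and
\begin{equation}\label{eq:plane}
S^2=2(ac-b^2)\,\wh\eta\,\wh\zeta,\qquad S^3=0\qquad\text{for } S=a\wh\eta+2b\,\eta\odot\zeta+c\wh\zeta .
\end{equation}

For a double form $\omega$ of top degree let $[\omega]$ be its value on an orthonormal frame in both factors, multiplied by the volume form. It does not change when the factors are transposed. If $R$ is the curvature of $g$, we put
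\[
\Eu(g)=\tfrac1m[R^m]=(2\pi)^m(m-1)!\,K_g\vol_g .
\]
The variation formula for $R$ and the Bianchi identity (see \cite{La}) give, for a variation $k=\delta g$ and a compactly supported function $f$,
\begin{equation}\label{eq:var}
\delta\int f\,\Eu(g)=-\frac12\int[\operatorname{Hess}f\cdot k\cdot R^{m-1}].
\end{equation}

\subsection{Two theorems of Gromov}

\begin{Thm}[{\cite[\S2.3.2]{Gr}}]\label{thm:nash}
Let $\mathcal D$ be a nonlinear differential operator with values in a vector bundle. Suppose that on an open set of jets its linearization has a right inverse which is a linear differential operator, with coefficients that are smooth functions of the jet. Let $u$ be a section with jets in this set, $W$ a compact set and $W'$ a neighbourhood of $W$. Then for every $C^\infty$-small $v$ supported in $W$ there is a smooth $u'$ with $\mathcal Du'=\mathcal Du+v$ and $u'=u$ outside $W'$. Moreover $u'\to u$ as $v\to0$.
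\end{Thm}

A \emph{principal subspace} of a bundle of $2$-jets is obtained by fixing a jet and a covector $\tau$, and adding all tensors $\tau\otimes\tau\otimes A$ to the second derivatives. An open set of $2$-jets is \emph{ample} if each component of its intersection with a principal subspace has that subspace as its convex hull.

\begin{Thm}[{\cite[\S2.4.3]{Gr}, \cite{Sp}}]\label{thm:ample}
Let $\mathcal R$ be an open ample set of $2$-jets of sections of a bundle over a compact manifold $U$. Let $u$ be a section. Suppose that $\mathcal R$ has a section which lifts $j^1u$ and equals $j^2u$ near $\partial U$. Then $u$ can be $C^0$-approximated by sections that equal $u$ near $\partial U$ and whose $2$-jets lie in $\mathcal R$.
\end{Thm}

\subsection{The integrand in a foliation}

Fix a volume form $\mu$, a function $t$ without critical points on an open set, and a vector field $\partial_t$ with $dt(\partial_t)=1$. We call the level sets of $t$ \emph{leaves}. A metric with volume form $\mu$ can be written uniquely as
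\[
g=N^2dt^2+\gamma_{ij}(dy^i+\beta^idt)(dy^j+\beta^jdt),\qquad N\,|dt|\,\vol_\gamma=\mu .
\]
Its unit normal is $\nu=(\partial_t-\beta)/N$ and its second fundamental form is
\[
h=(\partial_t\gamma-L_\beta\gamma)/2N.
\]
The symbols $\nabla$ and $\dv$ will refer to the leaves. The divergence of a vector density does not depend on $\gamma$ and commutes with $\partial_t$.

For any leafwise metric $\gamma$, with curvature $R_\gamma$, and any leafwise symmetric form $h$ we put
\[
\rho=R_\gamma-\tfrac12h^2,\qquad E(B)=[B\rho^{m-1}].
\]
With $a_j=\binom{m-1}{j}(-\frac12)^j$ we also put
\[
Q=\sum_{j=0}^{m-1}\frac{a_j}{2j+1}[h^{2j+1}R_\gamma^{m-1-j}],\qquad
F(B)=\sum_{j=0}^{m-1}\frac{a_j}{2j-1}[Bh^{2j}R_\gamma^{m-1-j}].
\]
Here $B$ is a symmetric form, so $E$ and $F$ are contravariant symmetric tensor densities. We regard $E$ as a quadratic form on covectors. It is the derivative of $Q$ with respect to $h$. If $(\gamma,h)$ comes from $g$, then $\rho$ is the restriction of $R$ to the leaves.

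\begin{Prop}\label{prop:formula}
We have $\Eu(g)=(-\partial_tQ+\dv V)\,|dt|$, where $V=Q\beta+\dv(NF)$.
\end{Prop}

\begin{proof}
Let $g_s$ be obtained by replacing $N$ with $N/s$. This replaces $\nu$ by $s\nu$, $h$ by $sh$ and $\rho$ by $\rho_s=R_\gamma-\frac12s^2h^2$. The Hessian of $f$ restricts to $\nabla^2f+s^2(\nu f)h$ on the leaves. By \eqref{eq:var},
\[
\frac d{ds}\int f\,\Eu(g_s)=\int N\Bigl(s^{-2}[\nabla^2f\,\rho_s^{m-1}]+(\nu f)[h\rho_s^{m-1}]\Bigr)|dt| .
\]
The coefficients of $g_s$ are rational in $s^2$ and its volume form is $\mu/s$. Hence $\Eu(g_s)$ is odd in $s$. Taking the odd primitive and setting $s=1$ gives
\[
\int f\,\Eu(g)=\int\bigl((\partial_tf-\beta f)Q+NF(\nabla^2f)\bigr)|dt|.\qedhere
\]
\end{proof}

\section{Solving for the shift}\label{sec:shift}

We now treat $\kappa=\partial_t\gamma$ as an independent variable, so that $h=(\kappa-L_\beta\gamma)/2N$. We also introduce a leafwise bivector density $\Xi$, and consider the operator
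\[
\mathcal D(\gamma,\kappa,\beta,\Xi)=(\gamma,\ \kappa,\ Q,\ V+\dv\Xi).
\]
It involves only derivatives along the leaves. Our aim is to show that Theorem~\ref{thm:nash} applies to it outside a set of jets of large codimension.

\subsection{The transposed system}

Let $c(X;Y,Z)=\nabla_Yh(Z,X)-\nabla_Zh(Y,X)$. For a symmetric form $H$ define a vector density $C(H)$ by
\[
C(H)(b)=\pm(m-1)\,[(b\otimes1)\,c\,H\rho^{m-2}].
\]
The sign is universal. It is fixed by the next proof and plays no role. Consider the following first order system for a $1$-form $\alpha$ and a function $\varphi$ on a leaf:
\begin{equation}\label{eq:sys}
d\alpha=0,\qquad E\bigl(d\varphi-h(\alpha)\bigr)+C(H)=0,\qquad\text{where } H=\operatorname{sym}\nabla\alpha+\varphi h .
\end{equation}

\begin{Lem}\label{lem:transpose}
A differential left inverse of the operator in \eqref{eq:sys} yields a differential right inverse of the linearization of $\mathcal D$.
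\end{Lem}

\begin{proof}
The linearization is triangular, so we may fix $\gamma$ and $\kappa$. Pair $(\delta Q,\delta V+\dv\delta\Xi)$ with $(f_1,-\alpha)$. The $\Xi$-component of the transposed operator is a nonzero multiple of $d\alpha$. A differential operator that vanishes on exact forms factors through $d$. Hence it suffices to compute the $\beta$-component for $\alpha=df_0$.

Extend the data on the leaf $t=0$ to a metric and put $f=f_0+tf_1$. Then $\varphi=\nu f=(f_1-\alpha(\beta))/N$. The tangential part of $\operatorname{Hess}f$ is $H$ and its mixed part is $d\varphi-h(\alpha)$. The part of $R$ with one normal index is $\pm c$.

Vary $\beta$ by $\psi(t)b$, with $\psi$ and $b$ compactly supported. Then $\delta g=2\psi\,b\odot dt$. Compare \eqref{eq:var} with Proposition~\ref{prop:formula}. In \eqref{eq:var} one further normal index must be supplied, either by the Hessian or by one factor $R$. As $\psi$ is arbitrary, we obtain on the leaf
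\[
\int\bigl(f_1\delta Q-\alpha(\delta V)\bigr)=\int\Bigl(E\bigl(d\varphi-h(\alpha)\bigr)+C(H)\Bigr)(b).
\]
So the transposed operator is \eqref{eq:sys}, up to invertible substitutions.
\end{proof}

\begin{Lem}\label{lem:symbol}
Suppose that $E\neq0$. Then the linear map $c\mapsto C$ on Codazzi tensors has rank at least $n+4$. If also $C\ne0$, the symbol of \eqref{eq:sys} is injective at a general covector $\xi$.
\end{Lem}

\begin{proof}
Choose $\xi_1$ with $[\wh\xi_1\rho^{m-1}]\neq0$. Expanding one factor $\rho$ we find $\xi_2,\xi_3$ with $[\wh\xi_1\wh\xi_2\wh\xi_3\rho^{m-2}]\ne0$. Let $\Pi$ be the span of these three covectors.

The Codazzi tensors built from $\Pi$ form an irreducible $SL(\Pi)$-module of dimension $8$. Send such a tensor to the function $C(\wh\xi)(b)$ of $\xi,b\in\Pi$. This map is equivariant and nonzero, hence injective.

Next take $c=\iota_X\rho$, where the vector $X$ is annihilated by $\Pi$. Contracting the identity $(b\otimes1)\wh\xi\rho^{m-1}=0$ with $X$ gives
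\[
\pm C(\wh\xi)(b)=b(X)E(\wh\xi)-\xi(X)E(b\odot\xi).
\]
This vanishes for $\xi,b\in\Pi$, and it determines $X$ (take $\xi=\xi_1$). Hence the rank is at least $8+(d-3)=n+4$.

The symbol is injective if $E\xi$ and $C(\wh\xi)$ are linearly independent. Since $C(\wh\xi)(\xi)=0$, this holds as soon as $E(\wh\xi)\neq0$ and $C(\wh\xi)\ne0$.
\end{proof}

\subsection{Regular jets}

For $k\ge0$ let $J_k$ be the complex affine variety of pairs consisting of a $(k+2)$-jet of a nondegenerate $\gamma$ and a $k$-jet of $h$ at $0\in\CC^d$. Let $J_{-1}$ be the variety of $1$-jets of $\gamma$. The ring $\mathcal O=\bigcup_k\CC[J_k]$ carries the total derivatives $D_1,\dots,D_d$.

Let $\mathcal M$ be the $\mathcal O[D]$-module generated by the components of $u=(\alpha,\varphi)$, with relations \eqref{eq:sys}. Here we divide densities by $\vol_\gamma$. Put
\[
\mathfrak a=\{r\in\mathcal O: ru=0\text{ in }\mathcal M\}.
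\]
Where some $r\in\mathfrak a$ is nonzero, the system has a differential left inverse with coefficients in $\mathcal O[r^{-1}]$.

\begin{Lem}\label{lem:generic}
The ideal $\mathfrak a$ is nonzero.
\end{Lem}

\begin{proof}
Let $\mathbb K$ be the fraction field of $\mathcal O$. If $\mathfrak a=0$, then $\mathbb K\otimes\mathcal M\ne0$. The fraction field $\mathbb L$ of its symmetric algebra is a differential field, generated over $\mathbb K$ by a nonzero solution $u$.

Suppose first that $H=0$. Since $E$ is invertible over $\mathbb K$, we get $d\varphi=h(\alpha)$. Differentiating $\nabla\alpha=-\varphi h$ now gives $\iota_\alpha\rho=\pm\varphi c$. For generic $\rho$ and $c$ this forces $u=0$. Hence $H\ne0$.

Linearize the last $d$ equations of \eqref{eq:sys} with respect to $(\varphi,h)$. We claim that the resulting first order operator has a symbol of rank $d$ at a general $\xi$. A covector $b$ annihilates the image of this symbol exactly when
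\begin{equation}\label{eq:b}
E(b\odot\xi)=0\qquad\text{and}\qquad[(b\odot\xi)BH\rho^{m-2}]=0\quad\text{for all }B .
\end{equation}
The condition that the rank be less than $d$ for all $\xi$ is closed in $(\rho,H)$ and homogeneous in $H$. So the set of $\rho$ for which it holds with some $H\ne0$ is closed. As our $\rho$ is generic, it suffices to prove the claim for $\rho=\gamma^2$ and every $H\neq0$.

In this case put $S=b\odot\xi$. Then \eqref{eq:b} says that
\[
\tr S=0,\qquad SH+HS-(\tr H)S-\tr(SH)I=0,
\]
now with matrix products. Taking the trace gives $\tr(SH)=0$. With $A=H-\frac12(\tr H)I$ we thus obtain $Ab\odot\xi+b\odot A\xi=0$. If $b\neq0$, then $b$ and $\xi$ are independent because $\tr S=0$. By unique factorization the general covector $\xi$ is an eigenvector of $A$. Hence $A$ is scalar, and then $A=0$. As $d\neq2$ this gives $H=0$, and the claim follows.

Finally consider the K\"ahler differentials $\Omega_{\mathbb L/\CC}$ as a module over the Ore domain $\mathbb L[D]$. Let $e$ be the number of components of $(\gamma,h)$. The module is generated by the differentials of these and of the $d+1$ components of $u$. The equations $d\alpha=0$ give $d-1$ independent relations, which involve only $\alpha$. By the claim the other equations give $d$ further independent relations. So the rank is at most $e+2-d<e$. But in characteristic zero the module contains $\mathbb L\otimes\Omega_{\mathbb K/\CC}$, which is free of rank $e$. This is a contradiction.
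\end{proof}

Let $Z_k\subset J_k$ be the zero set of $\mathfrak a\cap\CC[J_k]$. Since \eqref{eq:sys} is natural, $Z_k$ is invariant under changes of coordinates and under homotheties.

\begin{Prop}\label{prop:codim}
For large $k$ the set $Z_k\cap\{E\ne0\}$ has codimension greater than $n+1$.
\end{Prop}

\begin{proof}
Call a component of $Z_k$ \emph{large} if it has codimension at most $n+1$ and $E$ does not vanish identically on it. A large component of $Z_{k+1}$ lies in the preimage of a large component of $Z_k$. If the statement fails, there is therefore an infinite chain of large components. Their codimensions stabilize. So there is a variety $Y$ whose preimage in $J_l$ is a large component of $Z_l$ for all large $l$. Its ideal $\mathfrak p\subset\mathcal O$ is a minimal prime over $\mathfrak a$. It is nonzero by Lemma~\ref{lem:generic}. By Lemma~\ref{lem:symbol}, $C$ does not vanish identically on its zero set.

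Let $k$ be minimal such that $Y$ is pulled back from $J_k$. The connected group of jets of coordinate changes preserves $Y$ and is transitive on $J_{-1}$. Hence $k\geq0$. By minimality there is an $r\in\mathfrak p\cap\CC[J_k]$ whose differential along the fibres of $J_k\to J_{k-1}$ is nonzero at a general point of $Y$.

By varying the jets of the next order we can give the covector $Dr=(D_1r,\dots,D_dr)$ any value. Indeed, the products of a nonzero symbol with $\xi_1,\dots,\xi_d$ are linearly independent. If $k=0$ we vary the first derivatives of $h$ only by totally symmetric tensors, which suffices for the same reason. In all cases $\gamma$, $\rho$ and $c$ remain unchanged.

Write \eqref{eq:sys} as $\sum A_iD_iu+A_0u=0$. It now follows from Lemma~\ref{lem:symbol} that the matrix $\sum A_iD_ir$ has a left inverse over $\mathcal O_{\mathfrak p}$.

In $\mathcal M_{\mathfrak p}$ we have $u\ne0$, and $r^ju=0$ for some minimal $j\ge1$. Multiplying the system by $r^j$ gives
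\[
0=\sum_i A_i\,r^jD_iu=-j\Bigl(\sum_i A_iD_ir\Bigr)r^{j-1}u .
\]
Hence $r^{j-1}u=0$, a contradiction.
\end{proof}

The same proof applies to the system $\nabla\alpha=0$, which involves only $\gamma$. Its symbol is injective for all $\xi\neq0$, and the analogue of Lemma~\ref{lem:generic} follows from $\iota_\alpha R_\gamma=0$. We obtain a closed set $Z'_k$ of jets of $\gamma$, of codimension greater than $n+1$. From now on we fix a sufficiently large $k$.

\begin{Def}
A leafwise metric $\gamma$ is \emph{regular} if its leafwise jets avoid $Z'_k$. A pair $(\gamma,h)$ is \emph{regular} if in addition $E\neq0$ and its leafwise jets avoid $Z_k$.
\end{Def}

\begin{Cor}\label{cor:inverse}
\leavevmode
\begin{enumerate}
\item Theorem~\ref{thm:nash} applies to $\mathcal D$ wherever $(\gamma,h)$ is regular, also when the data depend on an additional variable $\theta\in S^1$.
\item If $\gamma$ is regular, there is a leafwise differential operator $\Lambda_\gamma$ from vector densities to symmetric tensor densities with $\dv\dv\Lambda_\gamma v=\dv v$. It depends smoothly on the jets of $\gamma$.
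\end{enumerate}
\end{Cor}

\begin{proof}
Take real parts of the left inverses and glue them by a partition of unity on the space of jets. For (i) apply Lemma~\ref{lem:transpose}. For (ii) transpose the resulting expression of $df$ in terms of $\nabla^2f$.
\end{proof}

\section{Indefinite curvature}\label{sec:indef}

Call a curvature tensor $\rho$ in dimension $d$ \emph{indefinite} if the quadratic form $E$ takes both signs. This does not depend on the metric used to define the bracket. We will need this property in order to move $h$ along the level sets of $Q$. In this section we arrange that it holds away from the critical points of a Morse function.

\subsection{Two algebraic lemmas}

\begin{Lem}\label{lem:ample}
Fix $\beta$ and $\mu$. The condition that the metric given by $(\gamma,\beta)$ has indefinite $\rho$ defines an open ample set of $2$-jets of $\gamma$.
\end{Lem}

\begin{proof}
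Along a principal subspace $\rho$ changes by $\wh\xi A$, where $\xi$ is fixed and $A$ is arbitrary. So $E$ varies affinely and fills an affine space $\mathbb A$. Its dimension is the rank of the form $(A,B)\mapsto[AB\wh\xi\rho^{m-2}]$. If this form is zero, there is nothing to prove. Otherwise it is nonzero on some pair $(\wh\eta,\wh\zeta)$, and \eqref{eq:plane} shows that $\dim\mathbb A\ge3$.

Let $P_\pm\subset\mathbb A$ be the sets of positive and negative semidefinite forms. They are closed and convex and contain no line, so their complements are connected. The union of the two complements is $\mathbb A$ minus at most one point, and hence is simply connected. By the Mayer--Vietoris sequence the set of indefinite forms in $\mathbb A$ is connected.

The direction space of $\mathbb A$ contains a nonzero traceless form. Every line in this direction has both ends in the indefinite set. Thus the convex hull of that set is $\mathbb A$.
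\end{proof}

For a symmetric form $S$ on Euclidean $d$-space $(\RR^d,\gamma)$, the polynomial $\sigma_m(S+s\gamma)$ is a multiple of the $(m-1)$-th derivative of $\det(S+s\gamma)$. So its roots are real. Let $a(S)$ be the second largest, counted with multiplicity, and put
\[
\mathcal C=\{S: \gamma S\text{ is indefinite and }a(S)<0\}.
\]

\begin{Lem}\label{lem:extend}
If $\gamma S$ is indefinite, then $a(S)\ne0$. For a Euclidean vector bundle of rank $d$ over a compact $n$-manifold, every field of forms in $\mathcal C$ over the boundary extends to one over the manifold.
\end{Lem}

\begin{proof}
For a unit covector $\eta$ put $p_\eta(s)=\sigma_{m-1}((S+s\gamma)|_{\ker\eta})$, and let $r(\eta)$ be its largest root. For $\rho=\gamma S$, the number $E(\wh\eta)$ is a positive multiple of $p_\eta(0)$. The polynomial
\[
\sigma_m(S+s\gamma+\tau\wh\eta)=\sigma_m(S+s\gamma)+\tau p_\eta(s)
\]
has only real roots for every real $\tau$. Hence the roots of $p_\eta$ interlace those of $\sigma_m(S+s\gamma)$. It follows that $p_\eta(a(S))\le0$ for all $\eta$, which gives the first statement. It also follows that $r(\eta)\geq a(S)$, and that $p_\eta(s)$ has the sign of $s-r(\eta)$ for $s>a(S)$. Therefore
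\begin{equation}\label{eq:interval}
S+s\gamma\in\mathcal C\quad\Longleftrightarrow\quad\min r<s<\max r .
\end{equation}

If $r$ is constant, the gradient of $\sigma_m$ vanishes at $S+r\gamma$. Then $r$ is a double root of $\sigma_m(S+s\gamma)$, and by Rolle's theorem $S$ has an eigenvalue of multiplicity at least $m+1$. This happens in codimension $\binom{m+2}2-1>n$. So a general extension of the given field has nonconstant $r$ at every point. Now add a multiple of $\gamma$ that satisfies \eqref{eq:interval} and vanishes on the boundary.
\end{proof}

\subsection{A model at the critical points}

\begin{Lem}\label{lem:model}
Let $t=\sum\pm x_i^2$ on $\RR^n$. There are $r>0$ and a metric $g_*$ near the ball $|x|\le2r$, with $\det g_*=1$ and $\Eu(g_*)=0$, such that the following hold.
\begin{enumerate}
\item For the foliation by $x_3$, the pair $(\gamma,h)$ is regular on the ball.
\item For the foliation by $t$, it is regular along the sphere $|x|=r$. There $\rho$ is indefinite, and is homotopic through indefinite fields to a field given by forms in $\mathcal C$.
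\end{enumerate}
The metric $g_*$ can be taken arbitrarily $C^0$-close to the Euclidean metric $I$.
\end{Lem}

\begin{proof}
We first choose the curvature at the origin. Let
\[
S=\operatorname{diag}(\lambda_1,\dots,\lambda_n)=\operatorname{diag}(2,-2,-1,1,\dots,1)
\]
and
\[
R_b=IS+b\,(dx_1\odot dx_2)(dx_3\odot dx_4).
\]
Write $\sigma_k(\lambda|i,j)$ for the symmetric function with $\lambda_i,\lambda_j$ omitted. The number $\sigma_k(\lambda|1,2)=\binom{2m-3}{k}-\binom{2m-3}{k-1}$ is positive for $k=m-2$, zero for $k=m-1$ and negative for $k=m$. Hence
\[
\sigma_m(S)=\sigma_m(\lambda|1,2)-4\sigma_{m-2}(\lambda|1,2)<0.
\]
By \eqref{eq:plane}, $[R_b^m]$ is a positive multiple of $\sigma_m(S)$ plus a positive multiple of $b^2$. Fix $b_0$ with $[R_{b_0}^m]=0$.

For a curvature tensor $R$ put $P_R(\xi,\eta)=[\wh\xi\,\wh\eta\,R^{m-1}]$. For $j\le4$ the term with $b$ does not contribute to $P_{R_b}(\xi,dx_j)$. So, up to a positive constant,
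\[
P_{R_b}(\xi,dx_j)=\sum_{i\neq j}k_{ij}\xi_i^2,\qquad k_{ij}=\sigma_{m-1}(\lambda|i,j).
\]
For $j\ge3$ the number $c_j=\sigma_{m-2}(\lambda|1,2,j)$ is positive, and
\begin{equation}\label{eq:signs}
k_{12}=0,\qquad k_{1j}=(-2-\lambda_j)c_j<0,\qquad k_{2j}=(2-\lambda_j)c_j>0 .
\end{equation}

Next we solve
\begin{equation}\label{eq:CK}
\det g=1,\qquad\Eu(g)=0,\qquad P_R(dx_1,dx_2)=x_1^2-x_2^2
\end{equation}
by the Cauchy--Kovalevskaya theorem, starting from $x_3=0$. Use the first equation to eliminate $g_{33}$. The second $x_3$-derivatives enter $R$ through $-\frac12\wh{dx_3}\,\partial_3^2g$. So the third equation does not involve $\partial_3^2g_{11}$ and can be solved for $\partial_3^2g_{44}$. The second can then be solved for $\partial_3^2g_{11}$, because $k_{13}\neq0$.

Take the other components and the Cauchy data from an even analytic metric of determinant one, equal to $I$ and with curvature $R_{b_0}$ at the origin. (Start from a quadratic metric and replace $x_3$ by $\int_0^{x_3}\sqrt{\det g}\,dx_3$.) By uniqueness the solution is even, so that $R(x)=R_{b_0}+O(|x|^2)$.

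Put $S(x)=S+a_0(x_1^2-x_2^2)I$. Since $\sigma_{m-2}(\lambda|1,2)\ne0$, we can choose $a_0$ so that $IS(x)$ satisfies the last equation of \eqref{eq:CK} up to $O(|x|^4)$. Every convex combination $R'$ of $R(x)$ and $IS(x)$ then satisfies
\begin{equation}\label{eq:R'}
R'=R_b+O(|x|^2),\qquad P_{R'}(dx_1,dx_2)=x_1^2-x_2^2+O(|x|^4)
\end{equation}
for some $b$ between $0$ and $b_0$.

We claim that for small $x\ne0$ the form $P_{R'}(\xi,\cdot)$ takes both signs, where $\xi=dt/|dt|$. Note that $\xi_i^2=x_i^2/|x|^2$. Let $\Gamma$ be the circle $\xi_3=\dots=\xi_n=0$. Outside any fixed neighbourhood of $\Gamma$, the form is negative on $dx_1$ and positive on $dx_2$ by \eqref{eq:signs}.

On $\Gamma$ put $v=\xi_2^2-\xi_1^2$. The values of $P_{R_b}(\xi,\cdot)$ on $dx_3$ and $dx_4$ have the signs of $2v+1$ and $2v-1$. So near $\Gamma$ it remains to find a negative value when $v\ge\frac14$ and a positive value when $v\le-\frac14$. In the first case \eqref{eq:signs} and \eqref{eq:R'} give
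\[
P_{R'}(\xi,dx_1)\le P_{R'}(\xi,dx_1)-P_{R_b}(\xi,dx_1)=|x|^2\bigl(-v\xi_2^2+o(1)\bigr)<0
\]
as $x\to0$ and $\xi\to\Gamma$. The second case is the same with $dx_2$. This proves the claim.

At the points with $x_1=x_2$ and $x_3=\dots=x_n=0$, the restriction of $S(x)$ to the leaf has eigenvalues $0,-1,1,\dots,1$. In the notation of Lemma~\ref{lem:extend} it has $a\le r(dx_3)<0$. By that lemma and the connectedness of the sphere, the restriction lies in $\mathcal C$ everywhere on a small sphere.

It remains to achieve regularity. Keep only the first two equations of \eqref{eq:CK}, and perturb the free data by all polynomials up to a large degree. This gives a finite dimensional family of solutions. Taking jets at the origin maps it submersively to the manifold of formal solutions of a given large order. Hence the same holds at all points of a small ball.

For any hypersurface with $E\ne0$ the equation $\Eu(g)=0$ can be solved for a second normal derivative of $\gamma$. So the leafwise jets of $\gamma$ and $h$ are among the free data of formal solutions. Now fix a small $r$. By Proposition~\ref{prop:codim} and Thom transversality, almost every member of the family has the required regularity. The other conditions are open.
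\end{proof}

\subsection{The background metric}

Fix a metric $g_0$ on $M$ with volume form $\mu$, and a density $\Omega$ with $\int_M\Omega=\int_M\Eu(g_0)$.

\begin{Prop}\label{prop:background}
There are a metric $g$ with volume form $\mu$, arbitrarily $C^0$-close to $g_0$, a compact domain $U\subset M$, a function $t$ without critical points on $U$, a leafwise symmetric form $h_1$ and a leafwise vector density $w$ on $U$ with the following properties.
\begin{enumerate}
\item $\Eu(g)=\Omega$ near $M\setminus\operatorname{int}U$.
\item Near $\partial U$, the fields $h_1$ and $w$ are the fields $h$ and $V$ of $g$, and $(\gamma,h_1)$ is regular.
\item On $U$, $\gamma$ is regular and $R_\gamma-\frac12h_1^2$ is indefinite.
\item With $q=Q(\gamma,h_1)$ we have $(-\partial_tq+\dv w)|dt|=\Omega$ on $U$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose a Morse function $t$. Near each critical point take coordinates in which $\mu$ is Lebesgue measure and $g_0(0)=I$. After composing $t$ with a diffeomorphism we may assume that $t=t(0)+\sum\pm x_i^2$ in these coordinates.

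The pullback of $\Omega$ under $x\mapsto\delta x$ tends to $0$ in $C^\infty$ as $\delta\to0$. Apply Corollary~\ref{cor:inverse}(i) to $g_*$ and the foliation by $x_3$. We subtract from $Q$ a cut-off $x_3$-primitive of this pullback and leave the other components of $\mathcal D$ unchanged. By Proposition~\ref{prop:formula} we obtain a small perturbation of $g_*$, with the same volume form, whose integrand is the pullback of $\Omega$ for $|x|\le\frac32r$. Scale it back, glue it to $g_0$ with a cutoff, and restore the volume form conformally. Let $U$ be the complement of the open balls $|x|<\delta r$.

By Lemmas~\ref{lem:model} and \ref{lem:extend}, the field $\rho$ near $\partial U$ extends to an indefinite field on $U$. The $2$-jets of $\gamma$ with a given $1$-jet map affinely onto all curvature tensors. So Lemma~\ref{lem:ample} and Theorem~\ref{thm:ample} give a metric $g$ that satisfies (i) and has indefinite $\rho$ on $U$. The density $\Omega-\Eu(g)$ has integral zero and compact support in the connected manifold $\operatorname{int}U$. It is therefore the divergence of a vector density $T$ with compact support there.

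We next provide places where $Q$ can be changed by large amounts. Let $\eta,\zeta$ be leafwise covectors such that the matrix $E'$ of $E$ on their span has negative determinant. By \eqref{eq:plane}, for a symmetric form $S$ built from $\eta$ and $\zeta$,
\[
Q(h+S)=Q(h)+E(S)+\lambda\det S,\qquad\lambda=-(m-1)[\wh\eta\,\wh\zeta\,h\rho^{m-2}].
\]
Suppose that $\lambda\ne0$ and take $S=(s-1)\lambda^{-1}\operatorname{adj}E'$ with $s\geq1$. This replaces $E'$ by $sE'$ and adds $(s^2-1)\lambda^{-1}\det E'$ to $Q$. Thus we can add to $Q$ any smooth density whose sign is opposite to that of $\lambda$, and $\rho$ stays indefinite.

The pairs $(\eta,\zeta)$ with $\det E'<0$ form an open set, and a general pair has $\wh\eta\,\wh\zeta\rho^{m-2}\neq0$. So we can cover $\operatorname{supp}T$ by finitely many small foliation boxes in $\operatorname{int}U$, with coordinates $(t,y)$, on whose closures there are constant $\eta,\zeta,A$ with
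\[
\det E'<0,\qquad[\wh\eta\,\wh\zeta A\rho^{m-2}]\ne0.
\]
Write $T=\sum T_j$ accordingly. In the $j$-th box choose two segments $y=y_j^\pm$ whose range in $t$ contains that of $\operatorname{supp}T_j$ in its interior. By general position we may take all segments disjoint.

Near the segments replace $t$ by
\[
t\pm L\epsilon^2\chi(t)\,\psi\bigl((y-y_j^\pm)/\epsilon\bigr).
\]
Here $\chi$ is a cutoff equal to $1$ on the segment, and $\psi$ has compact support and equals $\frac12A(y,y)$ near $0$. Along the segments this fixes $t$ and $dt$ and changes $h$ by $\pm LNA$. For large $L$ the density $\lambda$ thus has opposite signs on the two segments. For small $\epsilon$ the change of $t$ is $C^1$-small. Since $\rho$ is the restriction of the unchanged tensor $R$, the conditions on it persist, and the boxes remain foliation boxes.

With respect to the new $t$ we have
\[
\Omega=\Bigl(-\partial_t\bigl(Q+\textstyle\sum b_j\bigr)+\dv(V+v)\Bigr)|dt|,
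\]
where $-b_j$ is the $t$-component of $T_j$ and $v$ is the leafwise part of $T$. Choose densities $b_j^\pm$, supported in thin disjoint tubes around the segments and of sign opposite to $\lambda$, such that $b_j^++b_j^-$ and $b_j$ have the same integral over each plaque of the box. Then $\sum(b_j-b_j^+-b_j^-)=\dv Y$ with $Y$ compactly supported. Choose $h_1$ as above with $Q(\gamma,h_1)=Q+\sum(b_j^++b_j^-)$, and put $w=V+v-\partial_tY$. This gives (ii) and (iv).

Finally make $\gamma$ regular by a small perturbation away from $\partial U$. Since $E\ne0$, we can adjust $h_1$ so that $q$ does not change.
\end{proof}

\section{Corrugation}\label{sec:corr}

We can now state the main result.

\begin{Thm}\label{thm:main}
Let $(M,g_0)$ be a closed connected Riemannian manifold of even dimension $n\ge4$. Let $K$ be a smooth function with $\int_MK\,\vol_{g_0}=\chi(M)$. Then $g_0$ is a $C^0$-limit of smooth metrics $g$ with $K_g=K$ and $\vol_g=\vol_{g_0}$.
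\end{Thm}

Put $\Omega=(2\pi)^m(m-1)!\,K\vol_{g_0}$ and take the data of Proposition~\ref{prop:background}. We will replace $h_1$ by a family of loops $h(x,\theta)$, for $(x,\theta)\in U\times S^1$, which equals $h_1$ near $\partial U$ and satisfies
\begin{equation}\label{eq:loop}
Q(\gamma,h)=q,\qquad\langle h\rangle=\frac{\partial_t\gamma-L_\beta\gamma}{2N},\qquad N\langle F(\gamma,h)\rangle=S .
\end{equation}
Here
\[
S=NF(\gamma,h_1)+\Lambda_\gamma\bigl(w-q\beta-\dv(NF(\gamma,h_1))\bigr),
\]
so that by Corollary~\ref{cor:inverse}(ii)
\begin{equation}\label{eq:mean}
\bigl(-\partial_tq+\dv(q\beta+\dv S)\bigr)|dt|=\Omega .
\end{equation}
Write $\Phi(h)=(h,F(\gamma,h))$. The last two equations of \eqref{eq:loop} prescribe a value $\tau(x)$ for $\langle\Phi(h)\rangle$. On some open collar $\mathcal N$ of $\partial U$ we have $\tau=\Phi(h_1)$, and $(\gamma,h_1)$ is regular there.

The construction takes three lemmas. At a point $x$, call a covector $\eta$ \emph{admissible} for $h$ if $E(\wh\eta)=0$ and $E\eta\ne0$. Along the line $h+s\wh\eta$ the function $\Phi$ is affine, while $Q$ and $E\eta$ are constant. In particular $\rho$ remains indefinite. An admissible covector is a smooth point of the null cone of $E$, so it extends to a smooth admissible field for nearby $(x,h)$. A \emph{chain} is a finite sequence of steps along such lines, starting at $h_1(x)$.

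\begin{Lem}\label{lem:chains}
The values of $\Phi$ at the endpoints of chains have the whole target space as their convex hull. The values at the endpoints of chains with $\binom{d+1}2-1$ arbitrarily short steps span it affinely.
\end{Lem}

\begin{proof}
A quadratic form that vanishes on the null cone of the indefinite form $E$ is a multiple of $E$. Hence the admissible $\wh\eta$ span the tangent space of the hypersurface $Q=q$. Choose admissible fields that give a basis, and take one short step along each. The endpoints fill a neighbourhood of $h_1(x)$ in the hypersurface.

The polynomial $Q-q$ has degree $d$. It is irreducible over $\CC$, because its leading term is a multiple of $\det h$. An affine function of $\Phi(h)$ has degree at most $d-1$ in $h$. If it vanishes on the neighbourhood, it therefore vanishes for all $h$. The leading term of $F$ is a nonzero multiple of the cofactor matrix of $h$, and $d-1\ge2$. So the affine function is zero. This proves the second statement.

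A closed convex set that contains a line is invariant under translations along it. Hence the closed convex hull in question is invariant in the directions of all steps of all chains. It is thus an affine subspace, and by the second statement it is everything. A dense convex set is the whole space.
\end{proof}

Fix a compact set $W\subset\operatorname{int}U$ whose interior contains $U\setminus\mathcal N$.

\begin{Lem}\label{lem:loops}
There is a solution $h(x,\theta)$ of \eqref{eq:loop} with $E\ne0$ that equals $h_1$ near $\partial U$. It can be chosen so that $\Phi(h(x,S^1))$ spans affinely for $x\in W$, and so that $(\gamma,h)$ is regular outside a compact subset of $\operatorname{int}W\times S^1$.
\end{Lem}

\begin{proof}
To a sequence of steps $h^0,h^1,\dots,h^k$ we attach a loop that is based at $h^0$, passes through $h^k$ and has $\langle\Phi\rangle=\Phi(h^0)$. For $k=0$ it is constant. Otherwise go from $h^0$ to $h^1$, run through the loop of $h^1,\dots,h^k$, and return. Then go in the same way to $2h^0-h^1$, wait for the same time, and return. The average is correct because $\Phi$ is affine on the line. We parametrize all pieces so that they are constant near their ends.

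A chain at one point extends to nearby points $x$ by means of admissible fields. Multiply the lengths of its steps by cutoff functions of $x$, each equal to $1$ on the support of the next. This gives a family of loops over $U$ with $Q=q$, $E\neq0$ and $\langle\Phi\rangle=\Phi(h_1)$. Concatenation preserves these properties.

Cover $W$ by finitely many small sets on which the admissible fields in the proof of Lemma~\ref{lem:chains} are defined, and fix cutoffs supported in $\operatorname{int}U$. By compactness, finitely many chains with arbitrarily short steps give loops that span at all points of $W$. We take them so short that the loops are regular over $U\setminus\operatorname{int}W\subset\mathcal N$. Concatenate these with finitely many further loops, with cutoffs supported in $\operatorname{int}W$. By Lemma~\ref{lem:chains} we can achieve that $\tau(x)$ is an interior point of the convex hull of $\Phi(h(x,S^1))$ for all $x\in U\setminus\mathcal N$.

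Near such an $x$ choose finitely many smooth positive probability densities on $S^1$ for which the averages of $\Phi(h)$ are the vertices of a simplex around $\tau(x)$. Barycentric coordinates then give a density, smooth in $x$, with average $\tau(x)$. On $\mathcal N$ the uniform density has this property. Glue these densities by a partition of unity, using the uniform one outside a compact subset of $\operatorname{int}W$. Finally reparametrize $S^1$ so that the density becomes uniform.
\end{proof}

\begin{Lem}\label{lem:regular}
After an arbitrarily small perturbation of $\gamma,q,S,h$, supported over $\operatorname{int}W$ and preserving \eqref{eq:loop} and \eqref{eq:mean}, the pair $(\gamma,h)$ is regular on $U\times S^1$.
\end{Lem}

\begin{proof}
Replace $\gamma$ by a nearby $\gamma'$ and $q$ by $q+\dv Y$. Equation \eqref{eq:mean} is preserved if we add to $S$ the term
\[
\Lambda_{\gamma'}\bigl(\partial_tY-(\dv Y)\beta+\dv_\gamma S-\dv_{\gamma'}S\bigr).
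\]
It remains to solve \eqref{eq:loop}, which for each $x$ is a condition on a single loop.

Since $E\ne0$, the equation $Q=q$ can be restored for each $\theta$. We claim that for $x\in W$ the variations of the loop tangent to $Q=q$ change $\langle\Phi\rangle$ arbitrarily, even if they are required to vanish near a given $\theta_0$. Otherwise a nonzero linear form would annihilate $d\Phi(\ker E)$ along the loop outside a small interval. As $\partial_\theta h\in\ker E$, it would be constant on the corresponding arc of $\Phi(h)$. But this arc spans affinely if the interval is small enough.

So by the finite dimensional implicit function theorem, any finitely many solutions $(\delta\gamma,Y,\delta h)$ of the linearization of \eqref{eq:loop}, supported over $\operatorname{int}W$, are tangent to a smooth family of solutions.

These linearized solutions realize every leafwise jet of $(\delta\gamma,\delta h)$ at a given point $(x_0,\theta_0)$ over $\operatorname{int}W$. Indeed, choose $\delta\gamma$ and $\delta h$ with this jet, and choose $Y$ such that $\dv Y$ has the same jet as $\delta Q$. Correct $\delta h$ so that $\delta Q=\dv Y$ everywhere, which does not change the jet. Then correct the averages away from $\theta_0$.

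By compactness there is a finite dimensional family whose leafwise jet map is a submersion on a neighbourhood of the set where regularity is not yet known. Since $\dim(U\times S^1)=n+1$, the statement follows from Proposition~\ref{prop:codim} and Thom transversality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $U\times S^1$ put $\kappa=2Nh+L_\beta\gamma$ and $V=q\beta+\dv(NF(\gamma,h))$. Then $\mathcal D(\gamma,\kappa,\beta,0)=(\gamma,\kappa,q,V)$, and by \eqref{eq:loop} and \eqref{eq:mean}
\[
\langle\kappa\rangle=\partial_t\gamma,\qquad(-\partial_tq+\dv\langle V\rangle)|dt|=\Omega .
\]
The periodic fields
\[
G=\int_0^\theta(\kappa-\langle\kappa\rangle)\,d\theta,\qquad Y=\int_0^\theta(V-\langle V\rangle)\,d\theta
\]
vanish near $\partial U$. For $\epsilon>0$ set
\[
\gamma_\epsilon=\gamma+\epsilon G,\quad
\kappa_\epsilon=\kappa+\epsilon\,\partial_tG,\quad
q_\epsilon=q+\epsilon\dv Y,\quad
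V_\epsilon=V+\epsilon\,\partial_tY .
\]
With $\partial=\partial_t+\epsilon^{-1}\partial_\theta$ we have the exact identities
\begin{equation}\label{eq:exact}
\partial\gamma_\epsilon=\kappa_\epsilon,\qquad(-\partial q_\epsilon+\dv V_\epsilon)|dt|=\Omega .
\end{equation}

As $\epsilon\to0$ these four fields converge to $(\gamma,\kappa,q,V)$ in $C^\infty(U\times S^1)$. By Lemma~\ref{lem:regular} and Corollary~\ref{cor:inverse}(i) there are thus $\beta_\epsilon\to\beta$ and $\Xi_\epsilon$, equal to $\beta$ and $0$ near $\partial U$, with
\[
\mathcal D(\gamma_\epsilon,\kappa_\epsilon,\beta_\epsilon,\Xi_\epsilon)=(\gamma_\epsilon,\kappa_\epsilon,q_\epsilon,V_\epsilon).
\]

Now substitute $\theta=t/\epsilon$. This commutes with $\mathcal D$, which only differentiates along the leaves, and it turns $\partial$ into $\partial_t$. Let $g_\epsilon$ be the metric with volume form $\mu$ given by $\gamma_\epsilon$ and $\beta_\epsilon$ on $U$, and by $g$ elsewhere. Since $\dv\dv\Xi_\epsilon=0$, Proposition~\ref{prop:formula} and \eqref{eq:exact} give $\Eu(g_\epsilon)=\Omega$ on $U$. Outside $U$ this holds by Proposition~\ref{prop:background}(i). Finally $\gamma_\epsilon\to\gamma$ and $\beta_\epsilon\to\beta$ uniformly, so that $g_\epsilon$ is $C^0$-close to $g_0$.
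\end{proof}

\begin{Cor}\label{cor:KW}
A smooth function $K$ on a closed connected manifold $M$ of even dimension $n\geq4$ is the Gauss--Bonnet curvature of a smooth metric if and only if one of the following holds:
\begin{enumerate}
\item $\chi(M)>0$ and $K$ is positive somewhere;
\item $\chi(M)<0$ and $K$ is negative somewhere;
\item $\chi(M)=0$ and $K$ changes sign or vanishes identically.
\end{enumerate}
In particular $M$ has a metric of constant Gauss--Bonnet curvature, and it has one with $K_g=0$ if and only if $\chi(M)=0$.
\end{Cor}

\begin{proof}
The conditions say exactly that $\int_MK\mu=\chi(M)$ for some volume form $\mu$. Apply Theorem~\ref{thm:main} to any metric with this volume form.
\end{proof}

\end{document}
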